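\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,dsfont,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\one}{\mathds{1}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\osc}{osc}

\title{Concentration of entropy dissipation for scalar conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

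\begin{document}

\begin{abstract}
We prove that the entropy dissipation of a bounded entropy solution to a genuinely nonlinear scalar conservation law with smooth flux is concentrated on the jump set, in up to five space dimensions. In every dimension we prove the corresponding density estimate up to a power of a logarithm, so that the dissipation is carried by a set of codimension one. Both results allow a bounded source with any positive fractional regularity. In that class the number five is sharp: we construct a solution in six space dimensions which dissipates entropy on a compact set of continuity points. The proofs follow the dissipation across scales as a martingale which is, to high accuracy, a polynomial in the kinetic variable.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about bounded entropy solutions of
\begin{equation}\label{e:time}
u_t+\dv_x F(u)=g,\qquad x\in\R^n .
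\end{equation}
The case of main interest is $g=0$. Time plays no special role in our arguments, so we set $d=n+1$, $A(v)=(v,F(v))$, and work with the equation
\begin{equation}\label{e:main}
\dv A(u)=g \quad\text{in an open set }\Omega\subset\R^d,\qquad d\geq2 .
\end{equation}
We write $a=A'$ and make the following hypothesis throughout.

\begin{ass}\label{a:main}
The solution $u$ takes values in a compact interval $I$. For some integer $m$, we have $a\in C^m(I)$, and $a(v),a'(v),\dots,a^{(m)}(v)$ span $\R^d$ for each $v\in I$. The source $g$ belongs to $L^\infty(\Omega)\cap W^{s_0,1}_{loc}(\Omega)$ for some $s_0>0$.
\end{ass}

The condition on $a$ is Assumption 1.4 of \cite{Sil}. For smooth fluxes it is equivalent to the genuine nonlinearity condition of Lions, Perthame and Tadmor \cite{LPT}. The model case is the multidimensional Burgers equation, $a(v)=(1,v,\dots,v^{d-1})$.

Let $\mu\geq0$ be the kinetic entropy dissipation measure of $u$, and let $\nu$ be its projection on $\Omega$. The jump set is
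\[
J=\Big\{x\in\Omega:\ \limsup_{r\to0}\frac{\nu(B_r(x))}{r^{d-1}}>0\Big\}.
\]
De Lellis, Otto and Westdickenberg \cite{DOW} proved that $J$ is rectifiable of codimension one and that $u$ has traces on it. A well known conjecture, discussed in \cite{DOW,COW,Sil}, is that $\nu(\Omega\setminus J)=0$. In other words, all the entropy should be dissipated by shocks, as it is for $BV$ solutions.

In one space dimension, the conjecture was proved by De Lellis and Rivi\`ere \cite{DR} and, for general fluxes, by Bianchini and Marconi \cite{BM}. It was extended to solutions with signed entropy production by Marconi \cite{Mar2} and by Ancona, Marconi and Talamini \cite{AMT}. In several space dimensions, Silvestre \cite{Sil} showed for $g=0$ that $u$ is continuous at every point outside $J$, and that $\nu$ vanishes outside the closure $\overline J$. See also \cite{Daf,BBM} for continuous solutions. The passage from $\overline J$ to $J$ is a real issue, since the discontinuities of an entropy solution can be dense \cite{GJ}. The multidimensional problem is recorded as open in \cite{AMT}.

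Our first result proves the conjecture for \eqref{e:time} with $n\leq5$.

\begin{thm}\label{t:conc}
Let $u$ be an entropy solution of \eqref{e:main} under Assumption \ref{a:main}. If $d\leq6$, then $\nu(\Omega\setminus J)=0$.
\end{thm}

The second result holds in all dimensions. The conjecture would follow from it if we could take $N=0$.

\begin{thm}\label{t:log}
Let $u$ be an entropy solution of \eqref{e:main} under Assumption \ref{a:main}. There is an exponent $N$, depending only on $d$, $m$ and $s_0$, such that
\[
\liminf_{r\to0}\ |\log r|^N\,\frac{\nu(B_r(x))}{r^{d-1}}>0\qquad\text{for $\nu$-almost every }x .
\]
In particular, $\nu$ is concentrated on a set of Hausdorff dimension at most $d-1$.
\end{thm}

Bounds on the dimension of the set of non-Lebesgue points were obtained in \cite{LO,Mar1}. They do not restrict where $\nu$ lives, because the difficulty is to exclude dissipation at points where $u$ is continuous. Our third result shows that such dissipation does occur, starting exactly in the first dimension not covered by Theorem \ref{t:conc}.

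\begin{thm}\label{t:example}
Let $d\geq7$ and $a(v)=(1,v,\dots,v^{d-1})$. There are a source $g$, arbitrarily small in $L^\infty(\R^d)$ and belonging to $W^{s,1}_{loc}$ for every $s<1$, a bounded entropy solution $u$ of \eqref{e:main} in $\R^d$, and a compact set $K$ of Lebesgue measure zero, such that $u$ is continuous at every point of $K$ and $\nu(K)>0$. In particular, $\nu(\R^d\setminus J)>0$.
\end{thm}

Thus, under Assumption \ref{a:main}, concentration on $J$ holds for all solutions if and only if $d\leq6$, and for $d\geq7$ the logarithm in Theorem \ref{t:log} cannot be removed. The example is a quasi-entropy solution in the sense of \cite{AMT}, so the concentration property proved there in one space dimension does not extend to all dimensions.

Two cases of the conjecture remain open. We do not decide it for $g=0$ and $d\geq7$. There, Theorem \ref{t:log} is the best we can prove, and Theorem \ref{t:example} shows that a proof would have to break down under very small sources. We also do not treat the fluxes that are only $C^2$, which are allowed in \cite[Theorem 1.3]{Sil}.

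The starting point of the proofs is Kru\v{z}kov's doubling of variables \cite{Kru}. We keep one of the dissipation terms that are normally discarded; such terms are made explicit in Perthame's uniqueness proof \cite{Per}. The resulting estimate (Section \ref{s:doubling}) says that, near a point where dissipation takes place at the level $v$, the solution rarely takes the value $v$. When $u$ omits an interval of values, the dissipation at those levels has the form $c+\xi\cdot A(v)$. After rescaling, this is nearly a polynomial of degree $d$. We make this quantitative in Section \ref{s:degiorgi}, combining Serre's compensated integrability \cite{Ser1,Ser2} with a De Giorgi iteration. De Giorgi's method was brought to conservation laws in \cite{Sil}, and was combined with compensated integrability in \cite{SS}.

In Section \ref{s:martingale} we zoom in at a random point and obtain a martingale of such polynomials. The interval of omitted values can shrink only when the polynomial acquires a double root, which corresponds to a shock splitting in two. The splittings are far apart in scale, and this gives Theorem \ref{t:log} (Section \ref{s:log}). Repeated splittings require three double roots. A polynomial of degree at most six with three double roots does not change sign, and this gives Theorem \ref{t:conc} (Section \ref{s:conc}). In degree seven the splitting can go on forever, as we show in Section \ref{s:example}.

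\section{Preliminaries}

\subsection{Entropy solutions}

\begin{defn}
A bounded function $u$ is an entropy solution of \eqref{e:main} if $\dv q_\eta(u)\leq\eta'(u)g$ in the sense of distributions whenever $\eta\in C^2(\R)$ is convex and $q_\eta'=\eta'a$.
\end{defn}

We extend $a$ to a $C^m$ function on $\R$ and set $Q(u,v)=(A(u)-A(v))\one_{u>v}$. The definition is equivalent to \eqref{e:main} together with the inequalities
\begin{equation}\label{e:muv}
\mu_v:=g\one_{u>v}-\dv Q(u,v)\geq0\qquad\text{for all }v\in\R .
\end{equation}
The measures in the introduction are $\mu=\mu_v\otimes\mathrm dv$ and $\nu=\int\mu_v\dd v$. Since $Q(u,v)=\int_v^\infty a(t)\one_{u>t}\dd t$, for $w<v$ and $\varphi\in C^1_c(\Omega)$ we have
\begin{equation}\label{e:difference}
\mu_v(\varphi)-\mu_w(\varphi)=-\int_w^v\int_{\{u>t\}}a(t)\cdot\nabla\varphi\dd x\dd t-\int_{\{w<u\leq v\}}g\varphi\dd x .
\end{equation}
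Integrating \eqref{e:muv} against $\psi'(v)$, with $\psi\in C^1_c(\R)$, gives the kinetic formulation
\begin{equation}\label{e:kinetic}
\dv\int\psi(v)a(v)\one_{u>v}\dd v=\psi(u)g-\int\psi'(v)\mu_v\dd v .
\end{equation}
The function $-u$ is an entropy solution with flux $-A(-v)$ and source $-g$. Its measure at the level $-v$ is the left limit
\begin{equation}\label{e:left}
\mu_{v-}=-g\one_{u<v}-\dv Q(v,u)\geq0,
\end{equation}
which equals $\mu_v$ for all but countably many $v$.

The measure $\mu_v$ vanishes in any open set where $u\leq v$ a.e.\ or $u>v$ a.e. Testing \eqref{e:muv} with a cutoff, for concentric balls in $\Omega$ we get
\begin{equation}\label{e:caccioppoli}
\mu_v(B_{R'})\leq C\Big(\frac1{R-R'}+\|g\|_\infty\Big)\,|\{u>v\}\cap B_R| ,\qquad R'<R .
\end{equation}
Thus the measures $\mu_v$ are locally bounded uniformly in $v$, and $\nu(B_r)\leq Cr^{d-1}\osc_{B_{2r}}u$ for $r\leq1$. In particular, points of continuity of $u$ do not belong to $J$.

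\subsection{Consequences of the nonlinearity}

Assumption \ref{a:main} implies that, for all $|\xi|=1$ and $t>0$,
\begin{equation}\label{e:gn}
\|a\|_{C^1(I)}\leq C_0,\qquad|\{v\in I:|a(v)\cdot\xi|<t\}|\leq C_0t^{1/m}.
\end{equation}
The constant is uniform over compact subsets of $C^m(I)$ in which the spanning condition holds; see \cite[Section 2.3]{Sil}. The same is true on a slightly larger interval.

By \eqref{e:kinetic}, $a(v)\cdot\nabla_x\one_{u>v}$ is the $v$-derivative of a locally finite measure. Under \eqref{e:gn}, the averaging lemma \cite{LPT,TT} (see \cite{GL} for equations with a source) then gives $u\in W^{s,1}_{loc}$ for some $s>0$ depending on $m$. We fix $s\in(0,1)$, depending on $m$ and $s_0$, such that for every compact $U\subset\Omega$ and small $h\in\R^d$,
\begin{equation}\label{e:modulus}
\|u(\cdot+h)-u\|_{L^1(U)}+\|g(\cdot+h)-g\|_{L^1(U)}\leq C_U|h|^s .
\end{equation}

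\begin{lemma}\label{l:wronskian}
The function $W=\det(a,a',\dots,a^{(d-1)})$ has finitely many zeros in $I$.
\end{lemma}

\begin{proof}
Fix $v_0\in I$ and write $t=v-v_0$. The $m$-jets of the components of $a$ at $v_0$ are linearly independent. After a linear change of coordinates, $a_i=t^{j_i}+o(t^{j_i})$ with $0\leq j_1<\dots<j_d\leq m$. For $0\leq l\leq d-1$, the quantity $t^{l-j_i}a_i^{(l)}$ converges to $j_i(j_i-1)\cdots(j_i-l+1)$ as $t\to0$. The determinant of these limits is the Vandermonde determinant of the $j_i$, which is not zero. Hence $W\neq0$ for small $t\neq0$.
\end{proof}

\subsection{Two inequalities}

Serre's inequality \cite{Ser1,Ser2} states the following. If $T$ is a bounded, compactly supported field of symmetric positive semidefinite matrices on $\R^d$ whose row-wise divergence is a finite measure, then
\begin{equation}\label{e:serre}
\int(\det T)^{\frac1{d-1}}\dd x\leq C_d\,\big(|\dv T|(\R^d)\big)^{\frac d{d-1}} .
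\end{equation}
Ne\v{c}as' inequality, which is dual to \cite[Theorem III.3.1]{Gal}, states that for a ball $B$, $1<\sigma<\infty$ and $f\in L^\sigma(B)$,
\begin{equation}\label{e:necas}
\Big\|f-\fint_Bf\Big\|_{L^\sigma(B)}\leq C\|\nabla f\|_{W^{-1,\sigma}(B)} .
\end{equation}

\subsection{Notation}
\begin{itemize}
\item $\mu_v(\varphi)=\int\varphi\dd\mu_v$, and $\fint$ denotes an average.
\item $\gamma=1/(d-1)$.
\item For a function $P$ on $[-1,1]$, we write $\|P\|=\max_{[-1,1]}|P|$.
\item Continuity and oscillation of $u$ are understood up to sets of measure zero.
\end{itemize}

\section{Scaling}\label{s:scaling}

We call $k$ a \emph{regular level} if it is an interior point of $I$, $W(k)\neq0$ and $|\{u=k\}|=0$. All but countably many $k\in I$ are regular. Given a regular level and a small $\eps>0$, we use the anisotropic scaling of \cite[Section 3]{Sil}. Let $S$ be the linear map with
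\[
Se_{i+1}=\frac{\eps^i}{i!}a^{(i)}(k),\quad i=0,\dots,d-1,
\]
and put $E_r=S(B_r)$ and $\tilde u=(u-k)/\eps$. The norm of $S$ is bounded independently of $\eps$.

The function $y\mapsto\tilde u(x_0+rSy)$ is an entropy solution whose velocity, source and dissipation measures are
\begin{equation}\label{e:scaled}
\tilde a(v)=S^{-1}a(k+\eps v),\qquad\frac r\eps\,g(x_0+rSy),\qquad
B\mapsto\frac r\eps\,\frac{\mu_{k+\eps v}(x_0+rSB)}{|\det(rS)|}.
\end{equation}
By Taylor's formula, $\tilde a\to(1,v,\dots,v^{d-1})$ in $C^{d-1}([-1,1])$ as $\eps\to0$. Hence $\tilde a$ satisfies \eqref{e:gn} on $[-1,1]$ with $m=d-1$, uniformly for small $\eps$.

Let $\cP_\eps$ be the space of functions $v\mapsto c+\xi\cdot A(k+\eps v)$ on $[-1,1]$, with $c\in\R$ and $\xi\in\R^d$. It has a basis which converges to $1,v,\dots,v^d$ in $C^d([-1,1])$. This has two consequences. First, given $h>0$, for all sufficiently small $\eps$ we have
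\begin{equation}\label{e:markov}
\|P\|_{C^d([-1,1])}\leq C(d,h)\int_H|P|\qquad\text{for all $P\in\cP_\eps$ and all intervals }H\subset[-1,1],\ |H|\geq h .
\end{equation}
Second, each $P\in\cP_\eps$ is within $o(1)\|P\|$, in the $C^d$ norm, of a polynomial of degree at most $d$, where $o(1)\to0$ as $\eps\to0$. Note also that $P(\ell\,\cdot)\in\cP_{\eps\ell}$ if $P\in\cP_\eps$ and $0<\ell\leq1$.

\section{Doubling the variables}\label{s:doubling}

The following estimate measures the dissipation at a point $x$, at the level taken by the solution at a nearby point $y$.

\begin{prop}\label{p:doubling}
Let $0\leq\zeta\in C^1_c(\Omega)$. For all small $r$ and every probability density $K\in C^1_c(B_r)$,
\[
\int_\Omega\Big(\int\zeta(x)K(x-y)\dd\mu_{u(y)}(x)\Big)\dd y\leq Cr^s ,
\]
where $C$ does not depend on $K$ or $r$.
\end{prop}

\begin{proof}
Let $\psi(x,y)=\zeta(x)K(x-y)$. By \eqref{e:muv} with $v=u(y)$, the left hand side equals
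\[
\iint Q(u(x),u(y))\cdot\nabla_x\psi+g(x)\one_{u(x)>u(y)}\,\psi\dd x\dd y .
\]
By \eqref{e:left} in the variable $y$, with $v=u(x)$,
\[
\iint Q(u(x),u(y))\cdot\nabla_y\psi-g(y)\one_{u(x)>u(y)}\,\psi\dd x\dd y\geq0 .
\]
We add the two expressions. Since $(\nabla_x+\nabla_y)\psi=K(x-y)\nabla\zeta(x)$, the sum is at most
\[
C\int_{\supp\zeta}\int K(x-y)\big(|u(x)-u(y)|+|g(x)-g(y)|\big)\dd y\dd x .
\]
We conclude by \eqref{e:modulus}.
\end{proof}

\section{De Giorgi iteration}\label{s:degiorgi}

In the first two lemmas, $u$ is a bounded entropy solution in $B_2$, and \eqref{e:gn} is assumed only on some interval $I'$, which need not contain the range of $u$. All levels belong to $I'$. Constants depend on $d$, $m$, $C_0$ and $|I'|$, and exponents depend on $d$ and $m$.

\begin{lemma}\label{l:iso}
Let $q=p+h$ with $0<h\leq1$. For $1\leq R'<R\leq2$,
\begin{equation}\label{e:iso}
|\{u\geq q\}\cap B_{R'}|^{\frac{d-1}d}\leq Ch^{-N_0}\Big(\int_p^q\mu_v(B_R)\dd v+\Big(\|g\|_\infty+\frac1{R-R'}\Big)|\{u>p\}\cap B_R|\Big).
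\end{equation}
Moreover, if $\int_p^q\mu_v(B_2)\dd v+\|g\|_\infty\leq\Theta\leq1$, then
\begin{equation}\label{e:phases}
\min\big(|\{u\geq q\}\cap B_2|,\,|\{u<q\}\cap B_2|\big)\leq Ch^{-N_0}\big(\Theta+|\{p<u<q\}\cap B_2|\big).
\end{equation}
\end{lemma}

\begin{proof}
Take $\psi\in C_c^1((p,q))$ with $0\leq\psi\leq1$, $|\psi'|\leq C/h$ and $\psi=1$ on the middle third. Define
\[
T(x)=\int\psi\,a\otimes a\,\one_{u(x)>v}\dd v,\qquad G=\int\psi\,a\otimes a\dd v .
\]
Then $0\leq T\leq G$, with $T=0$ where $u\leq p$ and $T=G$ where $u\geq q$. By \eqref{e:gn}, $G\geq ch^{2m+1}\mathrm{Id}$. By \eqref{e:kinetic},
\[
|\dv T|\leq\frac Ch\int_p^q\mu_v\dd v+C|g|\one_{p<u<q}.
\]
We obtain \eqref{e:iso} by applying \eqref{e:serre} to $T$ multiplied by a cutoff between $B_{R'}$ and $B_R$.

For \eqref{e:phases}, let $f=\one_{u\geq q}$ and write $G\nabla f=\dv T-\dv(T-fG)$. The field $T-fG$ is bounded and vanishes outside $\{p<u<q\}$. Fix $1<\sigma<d/(d-1)$, so that finite measures embed in $W^{-1,\sigma}(B_2)$. Then
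\[
\|\nabla f\|_{W^{-1,\sigma}(B_2)}\leq Ch^{-2m-2}\big(\Theta+|\{p<u<q\}\cap B_2|^{1/\sigma}\big).
\]
We apply \eqref{e:necas} and raise the result to the power $\sigma$.
\end{proof}

The next lemma describes the dissipation over an interval of values that $u$ almost omits. It is important that the error is proportional to $\Theta$, however small $\Theta$ may be.

\begin{lemma}\label{l:gap}
There are $c,N>0$ with the following property. Let $0<\delta\leq1$, $q-p\geq2\delta$, and let $\rho,\Theta>0$ satisfy
\[
|\{p<u<q\}\cap B_2|\leq\rho\leq c\delta^N,\qquad\int_p^q\mu_v(B_2)\dd v+\|g\|_\infty\leq\Theta .
\]
Then for each $\varphi\in C^1_c(B_1)$ there are $c_\varphi\in\R$ and $\xi\in\R^d$ such that
\[
|\mu_v(\varphi)-c_\varphi-\xi\cdot A(v)|\leq C\|\varphi\|_{C^1}\,\rho^{\gamma/4}\,\Theta\qquad\text{for all }v\in[p+\delta,q-\delta].
\]
\end{lemma}

\begin{proof}
Let $V=|\{p+\delta<u\leq q-\delta\}\cap B_1|$. We use \eqref{e:difference} with $w=p+\delta$ and replace the set $\{u>t\}$ by $\{u>w\}$. This gives an approximation of the required form, with $\xi=-\int_{\{u>w\}}\nabla\varphi$ and with error $C\|\varphi\|_{C^1}(V+\rho\Theta)$. It remains to show that $V\leq\rho^{\gamma/4}\Theta$.

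If $\Theta\geq\rho^{1/2}$, this follows from $V\leq\rho$. Suppose that $\Theta<\rho^{1/2}$. By \eqref{e:phases} on $[p,p+\delta]$, one of the sets $\{u>p\}\cap B_2$ and $\{u<q\}\cap B_2$ has measure at most $C\delta^{-N_0}\rho^{1/2}\leq\rho^{1/3}$. Replacing $u$ by $-u$ if necessary, we assume it is the first. Let
\[
V_i=|\{u>p+(1-2^{-i})\delta\}\cap B_{1+2^{-i}}| .
\]
Each $V_i$ bounds the measure of $\{u\geq p+\delta\}\cap B_1$, so it is enough to find one with $V_i\leq\rho^{\gamma/4}\Theta$. By \eqref{e:iso}, there are $b=C\delta^{-N_1}$ and $\lambda>1$, the latter depending on $d$ and $m$, such that
\begin{equation}\label{e:recurrence}
V_{i+1}\leq b\lambda^{\gamma i}(\Theta+V_i)^{1+\gamma}.
\end{equation}
Let $t_i=\rho^{1/3}\lambda^{-i}$. As long as $V_i\leq t_i$ and $\Theta\leq t_i$, we get
\[
V_{i+1}\leq4b\lambda\rho^{\gamma/3}t_{i+1}\leq\rho^{\gamma/4}t_{i+1},
\]
provided that $c$ is small and $N$ is large. Both conditions hold for $i=0$. We stop at the first $i$ with $t_{i+1}<\Theta$, and obtain $V_{i+1}\leq\rho^{\gamma/4}\Theta$.
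\end{proof}

We return to a solution satisfying Assumption \ref{a:main}. The last lemma of this section converts an omitted interval into a lower bound for $\nu$.

\begin{lemma}\label{l:density}
There are $c>0$ and $N=N(d,m)$ with the following property. Let $0<\delta\leq1$, $[k-\delta,k+\delta]\subset I$, $x\in\supp\mu_k$ and $B_{2r}(x)\subset\Omega$. If
\[
r\|g\|_\infty\leq c\delta^N\qquad\text{and}\qquad|\{|u-k|<\delta\}\cap B_{2r}(x)|\leq c\delta^Nr^d,
\]
then $\nu(B_{2r}(x))\geq c\delta^Nr^{d-1}$.
\end{lemma}

\begin{proof}
By a translation and a dilation we take $x=0$ and $r=1$. If the conclusion fails, then \eqref{e:phases} on $[k,k+\delta]$ shows that one of the sets $\{u>k-\delta\}\cap B_2$ and $\{u<k+\delta\}\cap B_2$ has measure at most $Cc\,\delta^{N-N_0}$. By symmetry, assume it is the first.

Define $V_i$ as in the previous proof, with $p=k-\delta$ and with $\delta/2$ in place of $\delta$. We apply \eqref{e:iso} with $R'=1+2^{-i-1}$ and $R$ halfway between $R'$ and $1+2^{-i}$, and we bound $\mu_v(B_R)\leq C2^iV_i$ by \eqref{e:caccioppoli}. This gives \eqref{e:recurrence} with $\Theta=0$, for larger values of $C$, $N_1$ and $\lambda$. If $c$ is small and $N$ is large, then $V_i\leq V_0\lambda^{-i}$ by induction. Hence $u\leq k-\delta/2$ in $B_1$, so $\mu_k(B_1)=0$. This contradicts $0\in\supp\mu_k$.
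\end{proof}

\section{The dissipation as a martingale}\label{s:martingale}

We fix a regular level $k$, a function $0\leq\zeta\in C^1_c(\Omega)$ with $\mu_k(\zeta)>0$, and a number $\omega\in[0,1)$. There are two small parameters: a radius $r_0$, and then the number $\eps$ of Section \ref{s:scaling}, which is chosen after $r_0$. Constants in this section do not depend on $r_0$, $\eps$ or the index $j$. Set
\[
\bar\mu=\fint_{-\omega}^\omega\mu_{k+\eps v}\dd v\quad\text{if }\omega>0,\qquad\bar\mu=\mu_k\quad\text{if }\omega=0 .
\]
By \eqref{e:difference}, $\bar\mu(\zeta)\to\mu_k(\zeta)$ as $\eps\to0$. We use the rapidly decreasing scales
\[
r_{j+1}=r_j^{1+\beta},\qquad\beta=\frac s{16d}.
\]
For small $r_0$ we have $\sum_{i\geq j}r_i\leq2r_j$.

Let $X$ be a random point with law $\zeta\bar\mu/\bar\mu(\zeta)$. Let $U_0,U_1,\dots$ be independent of $X$ and of each other, with a fixed smooth density supported in $B_{1/4}$. Define
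\[
X_j=X+\sum_{i\geq j}r_iSU_i,\qquad\cF_j=\sigma(X_0,\dots,X_j).
\]
Then $X_j-X\in E_{r_j/2}$. Its density $\Phi_j$ is smooth, and $y\mapsto|\det(r_jS)|\Phi_j(r_jSy)$ is bounded in $C^1$ by a dimensional constant. For $v\in\R$ we define
\[
f_j(\cdot,v)=\Phi_j*(\zeta\mu_{k+\eps v}),\qquad\bar f_j=\Phi_j*(\zeta\bar\mu),\qquad M_j(v)=\frac{f_j(X_j,v)}{\bar f_j(X_j)} .
\]
The function $M_j$ is the profile of the dissipation in the kinetic variable, seen near $X$ at the scale $r_j$. It satisfies $M_j(0)=1$ if $\omega=0$, and $\fint_{-\omega}^\omega M_j=1$ if $\omega>0$.

The density of $X_j$ is $\bar f_j/\bar\mu(\zeta)$. Hence, if $U\subset\Omega$ is a fixed compact neighborhood of $\supp\zeta$, then for every $F\geq0$,
\begin{equation}\label{e:expectation}
\E\Big[\frac{F(X_j)}{\bar f_j(X_j)}\Big]\leq C\int_UF\dd x .
\end{equation}

\begin{lemma}\label{l:martingale}
For every $v$, we have $\E[M_{j+1}(v)\,|\,\cF_j]\leq M_j(v)$. If $\omega>0$, then $\int_{-\omega}^\omega\psi M_j\dd v$ is a martingale for every bounded $\psi$.
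\end{lemma}

\begin{proof}
Let $\phi_j$ be the density of $r_jSU_j$, so that $f_j=\phi_j*f_{j+1}$ and $\bar f_j=\phi_j*\bar f_{j+1}$. The $\sigma$-algebra $\cF_j$ is generated by $X_j$ and $U_0,\dots,U_{j-1}$, and the latter are independent of $(X_j,X_{j+1})$. So the conditional density of $X_{j+1}$ given $\cF_j$ is $\phi_j(X_j-y)\bar f_{j+1}(y)/\bar f_j(X_j)$. Therefore
\[
\E[M_{j+1}(v)\,|\,\cF_j]=\frac1{\bar f_j(X_j)}\int_{\{\bar f_{j+1}>0\}}\phi_j(X_j-y)f_{j+1}(y,v)\dd y\leq M_j(v).
\]
If $\omega>0$ and $\bar f_{j+1}(y)=0$, then $f_{j+1}(y,v)=0$ for a.e.\ $|v|<\omega$. This gives the second statement.
\end{proof}

Fix $\kappa>0$ with $N\kappa<s/8$ and $\kappa<s\gamma/64$, where $N$ is the exponent of Lemma \ref{l:gap} for $m=d-1$. Let $\cG$ be the event that the following inequalities hold, the first two for every $j\geq0$:
\begin{gather}
\fint_{X_j+E_{4r_j}}M_j(\tilde u(y))\dd y\leq r_j^{s/2},\label{e:G1}\\
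1+\frac1{|E_{r_j}|}\int_{-1}^1\mu_{k+\eps v}(X_j+E_{2r_j})\dd v\leq r_j^{-\kappa}\bar f_j(X_j),\label{e:G2}\\
\sup_{|v|\leq1}|M_0(v)-1|\leq r_0 .\label{e:G3}
\end{gather}

\begin{lemma}\label{l:good}
The probability of $\cG$ is as close to one as we wish if $r_0$ is small enough, and then $\eps$ is small enough.
\end{lemma}

\begin{proof}
By \eqref{e:expectation}, the expectation of the left hand side of \eqref{e:G1} is at most a constant times the integral in Proposition \ref{p:doubling}. Here $K$ is the convolution of $\Phi_j(-\cdot)$ with the uniform density on $E_{4r_j}$, which is supported in $B_{Cr_j}$. So \eqref{e:G1} fails with probability at most $Cr_j^{s/2}$.

By \eqref{e:expectation} and the uniform local bound on $\mu_v$, the left hand side of \eqref{e:G2} divided by $\bar f_j(X_j)$ has bounded expectation. So \eqref{e:G2} fails with probability at most $Cr_j^\kappa$. Both bounds have a small sum over $j$.

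Finally, $S^{-1}a(t)$ is bounded for $|t-k|\leq\eps$, so $\|a(t)\cdot\nabla\Phi_0\|_{L^1}\leq C/r_0$. From \eqref{e:difference} and \eqref{e:expectation},
\[
\E\sup_{|v|\leq1}|M_0(v)-1|\leq C\eps/r_0+C\,|\{|u-k|\leq\eps\}\cap\supp\zeta| .
\]
This tends to zero with $\eps$, because $k$ is regular.
\end{proof}

The next proposition passes information from one scale to the next. It is all that we will use about the event $\cG$, apart from \eqref{e:G3}.

\begin{prop}\label{p:step}
Suppose that $\cG$ occurs and that $M_{j-1}\geq r_{j-1}^{s/4}$ on an interval $(p,q)\subset[-1,1]$, for some $j\geq1$. Then:
\begin{enumerate}
\item[(i)] For $r_j\leq r\leq r_{j-1}$, we have $|\{p<\tilde u<q\}\cap(X+E_{3r})|\leq r^{s/7}|E_r|$.
\item[(ii)] There is $P\in\cP_\eps$ such that $|M_j-P|\leq r_j^\kappa$ on $[p+r_j^\kappa,\,q-r_j^\kappa]$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $X+E_{3r}\subset X_{j-1}+E_{4r_{j-1}}$, \eqref{e:G1} bounds the measure in (i) by
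\[
r_{j-1}^{s/4}|E_{4r_{j-1}}|\leq4^dr_{j-1}^{s/4-d\beta}|E_r|=4^dr_{j-1}^{3s/16}|E_r|\leq r^{s/7}|E_r| .
\]

For (ii), we apply Lemma \ref{l:gap} to $y\mapsto\tilde u(X_j+r_jSy)$, with $I'=[-1,1]$ and $\delta=r_j^\kappa$. Since $X_j+E_{2r_j}\subset X+E_{3r_j}$, part (i) allows us to take $\rho=r_j^{s/8}$, and $\rho\leq c\delta^N$ by the choice of $\kappa$. By \eqref{e:scaled} and \eqref{e:G2}, we can take
\[
\Theta=C\,\frac{r_j}\eps\,r_j^{-\kappa}\bar f_j(X_j).
\]
The test function $\varphi(y)=|\det(r_jS)|\,\Phi_j(-r_jSy)\,\zeta(X_j+r_jSy)$ is bounded in $C^1$. Its integral against the rescaled dissipation measure at the level $v$ is $(r_j/\eps)f_j(X_j,v)$. Dividing the conclusion of the lemma by $(r_j/\eps)\bar f_j(X_j)$, we obtain (ii) with error $Cr_j^{s\gamma/32-\kappa}\leq r_j^\kappa$.
\end{proof}

\section{The density estimate in every dimension}\label{s:log}

We show that the omitted interval shrinks at most geometrically in $j$. The logarithm appears because $j$ is of order $\log|\log r_j|$.

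\begin{proof}[Proof of Theorem \ref{t:log}]
It is enough to prove the estimate for $\zeta\mu_k$-almost every point, with $k$ and $\zeta$ as in Section \ref{s:martingale}. We take $\omega=0$, so that the law of $X$ does not depend on $r_0$ or $\eps$. For a small dimensional constant $c_1\in(0,1/2)$, define
\[
\ell_0=1,\qquad Y_j=\fint_{-\ell_{j-1}}^{\ell_{j-1}}M_j\dd v,\qquad\ell_j=\frac{c_1\ell_{j-1}}{1+Y_j}.
\]
Let $\mathcal A_j\in\cF_j$ be the event that $|M_i-1|\leq1/2$ on $[-\ell_i,\ell_i]$ for all $i\leq j$. On $\mathcal A_{j-1}$, Lemma \ref{l:martingale} gives $\E[Y_j|\cF_{j-1}]\leq3/2$. With $L=5/(2c_1)$, it follows by induction that $\E[\one_{\mathcal A_j}/\ell_j]\leq L^j$.

Let $\theta>0$. By Markov's inequality, outside an event of probability $2\theta$,
\begin{equation}\label{e:ell}
\text{for every $j\geq 0$, if $\mathcal A_j$ occurs then }\ell_j\geq\theta(2L)^{-j}.
\end{equation}
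We choose $r_0$ and $\eps$ so that $\PP(\cG)\geq1-\theta$ and $10r_j^\kappa\leq\theta(2L)^{-j}$ for all $j$. From now on we assume $\cG$ and \eqref{e:ell}.

We claim that every $\mathcal A_j$ occurs. For $j=0$ this follows from \eqref{e:G3}. If $\mathcal A_{j-1}$ occurs, then $\ell_{j-1}\geq10r_j^\kappa$. Proposition \ref{p:step}(ii) gives $P\in\cP_\eps$ with $|M_j-P|\leq1/10$ on $[-\ell_{j-1}/2,\ell_{j-1}/2]$. The average of $|P|$ on this interval is at most $2Y_j+1$. By \eqref{e:markov} in $\cP_{\eps\ell_{j-1}}$, we get $|P'|\leq C_d(1+Y_j)/\ell_{j-1}$ there. Since $M_j(0)=1$, it follows that
\[
|M_j-1|\leq\tfrac15+C_dc_1\leq\tfrac12\qquad\text{on }[-\ell_j,\ell_j].
\]
This proves the claim.

Given a small $r$, choose $j$ with $r_{j+1}\leq r\leq r_j$. Then $(1+\beta)^j\leq|\log r|$, and so $\ell_j\geq\theta|\log r|^{-N_2}$ with $N_2=\log(2L)/\log(1+\beta)$. Put $\delta=\eps\theta|\log r|^{-N_2}$. The parameter $\eps$ is now fixed, and $E_{3r}\supset B_{2c_\eps r}$ for some $c_\eps>0$. By Proposition \ref{p:step}(i),
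\[
|\{|u-k|<\delta\}\cap B_{2c_\eps r}(X)|\leq Cr^{d+s/7}.
\]
Almost surely $X\in\supp\mu_k$. Thus Lemma \ref{l:density} applies for all small $r$, and gives
\[
\nu(B_{2c_\eps r}(X))\geq c\,(\eps\theta)^N|\log r|^{-NN_2}(c_\eps r)^{d-1}.
\]
So the estimate of the theorem holds at $X$ with probability at least $1-3\theta$, and $\theta$ is arbitrary.

By the usual covering argument, the set where this estimate holds is $\cH^t$-negligible for every $t>d-1$.
\end{proof}

\section{Concentration on the jump set}\label{s:conc}

The main point is that, for $d\leq6$, the omitted interval survives with a definite probability.

\begin{prop}\label{p:survival}
Let $d\leq6$. There are $\omega>0$ and $c_*>0$, depending only on $d$, such that in the setting of Section \ref{s:martingale} we have $\PP(X\in J)\geq c_*$ if $r_0$ is small enough, and then $\eps$ is small enough.
\end{prop}

\begin{proof}
The parameters are chosen in the order $\omega$, $\delta_0$, $r_0$, $\eps$, each one small in terms of the previous ones. We set $\delta_j=2^{-j}\delta_0$. In this proof $c$, $C$, $C_1$, $C_2$, $c_2$ depend only on $d$, and $C_\omega$ depends on $d$ and $\omega$.

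\medskip
\emph{Step 1: the intervals.} Let $P_j\in\cP_\eps$ be the orthogonal projection of $M_j$ on $\cP_\eps$ in $L^2(-\omega,\omega)$. By Lemma \ref{l:martingale}, $P_j$ is a martingale. Since $M_j\geq0$ has average one on $(-\omega,\omega)$, \eqref{e:markov} gives
\begin{equation}\label{e:bounded}
\fint_{-\omega}^\omega P_j=1,\qquad\|P_j\|_{C^d([-1,1])}\leq C_\omega .
\end{equation}
Let $p_0=-1$ and $q_0=1$. Given $p_{j-1}$ and $q_{j-1}$, put $I_j=[p_{j-1}+\delta_j,\,q_{j-1}-\delta_j]$. Let $p_j$ be the largest $v\leq0$ in $I_j$ with $P_j(v)\leq2\delta_j^2$, or the left endpoint of $I_j$ if there is none. Define $q_j\geq0$ symmetrically. We stop at the first time $\tau\leq\infty$ at which $p_\tau>-2\omega$ or $q_\tau<2\omega$.

On $\cG$, we have
\begin{equation}\label{e:close}
|M_j-P_j|\leq\delta_j^2\quad\text{on }I_j,\qquad1\leq j\leq\tau .
\end{equation}
Indeed, $M_{j-1}\geq\delta_{j-1}^2\geq r_{j-1}^{s/4}$ on $(p_{j-1},q_{j-1})$, by \eqref{e:G3} if $j=1$ and by induction otherwise. Proposition \ref{p:step}(ii) gives $P\in\cP_\eps$ with $|M_j-P|\leq r_j^\kappa$ on $I_j\supset[-\omega,\omega]$. Projecting, we get $\|P_j-P\|\leq C_\omega r_j^\kappa$. This implies \eqref{e:close} if $r_0$ is small.

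If $\cG$ occurs and $\tau=\infty$, then $M_j\geq\delta_j^2$ on $(-2\omega,2\omega)$ for all $j$. In particular $M_j(0)>0$ for all $j$, so $X\in\supp\mu_k$. By Proposition \ref{p:step}(i), the set $\{|u-k|<2\omega\eps\}$ has density zero at $X$. Lemma \ref{l:density} then gives $X\in J$. It remains to bound $\PP(\cG\cap\{\tau=\infty\})$ from below.

\medskip
\emph{Step 2: double roots appear and persist.} Call $j\leq\tau$ a \emph{left cut} if $p_j\geq p_{j-1}+2\delta_j$, and define right cuts symmetrically. The steps that are not left cuts move $p_j$ by at most $2\sum_{j\geq1}\delta_j=2\delta_0$ in total.

Let $j$ be a left cut and assume $\cG$. Then $P_j(p_j)\leq2\delta_j^2$. By \eqref{e:close}, $P_j\geq-\delta_j^2$ on $[p_j-\delta_j,p_j+4\delta_j]\subset I_j$. The bound on $P_j''$ in \eqref{e:bounded} gives
\begin{equation}\label{e:root}
|P_j(p_j)|\leq2\delta_j^2,\qquad|P_j'(p_j)|\leq C_\omega\delta_j,\qquad M_j\leq C_\omega\delta_j^2\ \text{ on }H_j:=[p_j+2\delta_j,p_j+4\delta_j].
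\end{equation}
The interval $H_j$ is $\cF_j$-measurable. By the maximal inequality for nonnegative supermartingales, the bound
\[
\sup_{i\geq j}\int_{H_j}M_i\leq\delta_j^{-1/2}\int_{H_j}M_j
\]
fails with probability at most $\delta_j^{1/2}$. Let $\cG'\subset\cG$ be the event on which this bound holds at all left cuts, and its mirror image holds at all right cuts. Then $\PP(\cG\setminus\cG')\leq C\delta_0^{1/2}$.

Assume $\cG'$. Let $i\leq\tau$, and let $j$ be the last left cut strictly before $i$. Then $p_{i-1}+\delta_i\leq p_j+2\delta_j$, so $H_j\subset I_i$. By \eqref{e:close} and \eqref{e:root}, $\fint_{H_j}|P_i|\leq C_\omega\delta_j^{3/2}$. Taylor's formula and \eqref{e:bounded} now give
\begin{equation}\label{e:persist}
|P_i(p_j)|+|P_i'(p_j)|\leq C_\omega\delta_j^{1/2}.
\end{equation}
The same holds at $q_{j'}$, with $\delta_{j'}$ in place of $\delta_j$, if $j'$ is the last right cut strictly before $i$.

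\medskip
\emph{Step 3: stopping is expensive.} Define
\[
Z_j=\int_{-1}^1P_j\dd v+C_1\int_{-1}^1M_j\dd v .
\]
We claim that, for suitable $C_1$, $C_2$ and $c_2$,
\begin{equation}\label{e:claim}
\sup_jZ_j\geq\Lambda:=\frac{c_2}\omega-C_2\qquad\text{on }\cG'\cap\{\tau<\infty\}.
\end{equation}
By symmetry, suppose that $p_\tau>-2\omega$. There is then at least one left cut. Call a left cut $i$ \emph{long} if it is the first one, or if the previous left cut $j$ satisfies $p_i-p_j\geq\delta_j^{1/10}$. Let $i$ be the last long left cut. Then
\[
p_\tau-p_i\leq\sum_j\delta_j^{1/10}+2\delta_0\leq\omega,
\]
so $-3\omega\leq p_i\leq0$. We have $P_i(p_i)\leq1/2$, while $P_i\geq1$ somewhere in $[-\omega,\omega]$. Hence $\|P_i'\|\geq1/(8\omega)$, and by \eqref{e:markov},
\begin{equation}\label{e:large}
\|P_i\|\geq c/\omega .
\end{equation}

Suppose first that $i$ is the first left cut, or that there is no right cut before $i$. Then $I_i$ contains $[-1/2,0]$ or $[0,1/2]$. By \eqref{e:markov} and \eqref{e:close}, $\|P_i\|\leq C(1+\int_{-1}^1M_i)$. Taking $C_1=3C$, we get $Z_i\geq\|P_i\|-C_1$, which proves \eqref{e:claim} in this case.

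Otherwise, let $j$ and $j'$ be the last left and right cuts strictly before $i$. Put $z_1=p_j$, $z_2=p_i$ and $z_3=q_{j'}$, so that $z_2-z_1\geq\delta_j^{1/10}$ and $z_3-z_2\geq2\omega$. By \eqref{e:root} and \eqref{e:persist}, $|P_i|+|P_i'|$ is at most $C_\omega\delta_j^{1/2}$ at $z_1$ and $z_2$, and at most $C_\omega\delta_0^{1/2}$ at $z_3$.

Consider the divided differences of $P_i$ at consecutive nodes of the list $z_1,z_1,z_2,z_2,z_3,z_3$. Those involving only $z_1$ and $z_2$ are at most $C_\omega\delta_j^{1/2-3/10}$. Those involving only $z_3$ are at most $C_\omega\delta_0^{1/2}$. The others are computed from these by dividing by numbers not smaller than $2\omega$. So all of them are at most $C_\omega\delta_0^{1/5}$.

For small $\eps$, there is a polynomial $P^*$ of degree at most $d$ with $\|P_i-P^*\|_{C^d}\leq\delta_0$. Its divided differences of order at most $d$ are within $\delta_0$ of those of $P_i$, and those of higher order vanish. Since $d\leq6$, Newton's interpolation formula for $P^*$ gives a constant $L$ such that
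\[
\big\|P_i-L(v-z_1)^2(v-z_2)^2(v-z_3)^2\big\|\leq C_\omega\delta_0^{1/5}\leq\tfrac12 .
\]
This is the only place where the restriction on $d$ is used. The average of $P_i$ on $(-\omega,\omega)$ is one, so $L>0$ and the polynomial above is nonnegative. Therefore $Z_i\geq\int_{-1}^1P_i\geq c\|P_i\|-C$. With \eqref{e:large}, this proves \eqref{e:claim}.

\medskip
\emph{Step 4: conclusion.} We fix $\omega$ so that $\Lambda\geq6+6C_1$. By \eqref{e:bounded}, there is a constant $D=C_\omega$ such that $Z_j+D$ is a nonnegative supermartingale. On the event \eqref{e:G3}, which belongs to $\cF_0$, we have $Z_0\leq3+3C_1\leq\Lambda/2$. By \eqref{e:claim} and the maximal inequality,
\[
\PP(\cG'\cap\{\tau<\infty\})\leq\frac{\Lambda/2+D}{\Lambda+D}=:1-2c_* .
\]
The number $c_*>0$ depends only on $d$. Choosing the remaining parameters so that $\PP(\cG')\geq1-c_*$, we get $\PP(\cG'\cap\{\tau=\infty\})\geq c_*$.
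\end{proof}

\begin{proof}[Proof of Theorem \ref{t:conc}]
Fix a countable family of functions $\zeta\in C^1_c(\Omega)$, with $0\leq\zeta\leq1$, which contains a cutoff between any compact set and any of its open neighborhoods. Suppose that $\nu(\Omega\setminus J)>0$. Then there is a regular level $k$ with $\mu_k(\Omega\setminus J)>0$ which is a Lebesgue point of $v\mapsto\int_J\zeta\dd\mu_v$ for every $\zeta$ in the family.

Take a compact subset of $\Omega\setminus J$ with positive $\mu_k$ measure, and an open neighborhood of it with almost the same measure. The corresponding cutoff satisfies $\mu_k(\zeta)>0$ and $\int_J\zeta\dd\mu_k\leq\frac12c_*\mu_k(\zeta)$. For this choice of $k$ and $\zeta$,
\[
\lim_{\eps\to0}\PP(X\in J)=\lim_{\eps\to0}\frac1{\bar\mu(\zeta)}\int_J\zeta\dd\bar\mu\leq\frac{c_*}2 .
\]
This contradicts Proposition \ref{p:survival}.
\end{proof}

\begin{remark}
Let $g=0$ and $3\leq d\leq6$. For every $\eta\in C^2$, \eqref{e:kinetic} gives $|\dv q_\eta(u)|\leq C\nu$. Since $\nu(B_r)\leq Cr^{d-1}$, Theorem \ref{t:conc} shows that this measure is absolutely continuous with respect to the restriction of $\cH^{d-1}$ to $J$. Its density is computed by blowing up, using the normal $\mathbf n$ and the traces $u^\pm$ provided by \cite{DOW}. We recover the formula valid for $BV$ solutions,
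\[
\dv q_\eta(u)=\big(q_\eta(u^+)-q_\eta(u^-)\big)\cdot\mathbf n\ \cH^{d-1}|_J .
\]
\end{remark}

\section{Dissipation away from the jump set}\label{s:example}

In this section we prove Theorem \ref{t:example}. It is enough to do so for $d=7$, since we can extend the solution as a constant in additional variables. We repeat two operations. The first corrugates a planar shock until each face is on the verge of splitting. It is a lamination, as in convex integration; non-planar shocks between two constant states are studied in \cite{Ser3}. The second operation splits each face in two.

For a polynomial $P$ of degree at most seven, let $\xi_P$ be the vector with $P'=\xi_P\cdot a$. At each finite stage, our function will be a finite sum of bounded continuous $W^{1,1}_{loc}$ functions multiplied by characteristic functions of sets of locally finite perimeter. By the chain rule in $BV$ \cite{AFP}, such a function is an entropy solution with source $a(u)\cdot\nabla u$, where $\nabla u$ is the absolutely continuous part of the gradient, provided that the following holds at $\cH^6$-almost every jump. If $u^-<u^+$ are the traces and $\xi_P$ is a normal pointing towards $u^+$, then
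\begin{equation}\label{e:oleinik}
P(u^+)=P(u^-)\leq P(v)\qquad\text{for all }v\in[u^-,u^+].
\end{equation}
In that case $\mu_v$ lives on the jump set, with density $(P(v)-P(u^-))\one_{u^-<v<u^+}/|\xi_P|$ with respect to $\cH^6$, for almost every $v$.

\subsection{Splitting polynomials}

A \emph{type} consists of a polynomial $P$ of degree seven with simple real roots, together with four marked roots $p^*<p<q<q^*$ such that $P>0$ on $(p,q)$. Let $w_1,w_2,w_3$ be the other roots, and write
\[
P=\Pi R,\qquad\Pi=(v-p^*)(v-p)(q-v)(q^*-v).
\]
For a small $b\geq0$, let $X=v-p+b$, $Y=q+b-v$ and $\tau_i=\big(\frac{q+b-w_i}{p-b-w_i}\big)^{1/2}>0$. The cubic $R$ is a positive multiple of
\[
\prod_{i=1}^3(Y+\tau_i^2X)=Y(Y-e_2X)^2+X(e_1Y-e_3X)^2,
\]
where $e_1,e_2,e_3$ are the elementary symmetric functions of the $\tau_i$. This is the classical representation of a positive polynomial on an interval \cite{KS}. It follows by computing the squared modulus of $\prod_i(\sqrt Y+\mathrm i\tau_i\sqrt X)$. Hence, for small $b>0$, $P$ is a sum of positive multiples of
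\[
P_1=\Pi\cdot(q+b-v)(v-c_1)^2\qquad\text{and}\qquad P_2=\Pi\cdot(v-p+b)(v-c_2)^2,\qquad c_1,c_2\in(p,q).
\]
The leading coefficient of $P_1$ is negative and that of $P_2$ is positive. The reflection $v\mapsto-v$ exchanges their roles. We denote by $z$ the value of $e_2$ at $b=0$. It depends only on the type, and $(q-c_1)/(c_1-p)\to z$ as $b\to0$.

For small $\eps>0$, the polynomial $P_i-\eps$ has seven simple real roots. Two of them, $c'<c''$, are close to $c_i$, and we mark the perturbations of the others with a tilde. The \emph{left child} is the type with polynomial $P_i-\eps$ and marked roots $\tilde p^*,\tilde p,c',c''$. The \emph{right child} has marked roots $c',c'',\tilde q,\tilde q^*$. We allow the polynomials to be multiplied by positive constants. The intervals $[\tilde p,c']$ and $[c'',\tilde q]$ are contained in $[p,q]$.

Let us compute, for the children of $P_1$, the ratio $\varrho$ between the length of their interval and $q-p$, and their parameter $z'$, in the limit $\eps\to0$ and then $b\to0$.
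\begin{itemize}
\item For the left child, $\varrho=1/(1+z)$. The unmarked roots tend to $q,q,q^*$. Two of the numbers $\tau_i^2$ tend to $z/(1+z)$, and the third to a number between this and $1$. So $3z/(1+z)\leq z'\leq3$.
\item For the right child, $\varrho=z/(1+z)$. The unmarked roots tend to $p,p^*,q$. The numbers $\tau_i^2$ tend to $1+z$, to a number less than $1+z$, and to $0$. So $z'\leq1+z$.
\end{itemize}
We always choose $b$, and then $\eps$, so small that the children of $P_1$ satisfy
\begin{equation}\label{e:children}
\text{left: }\ \varrho\leq\frac2{2+z},\quad\frac{2z}{1+z}\leq z'\leq4;\qquad\qquad\text{right: }\ \varrho\leq\frac{2z}{1+2z},\quad z'\leq z+2,
\end{equation}
and that the children of $P_2$ satisfy the same inequalities after reflection.

\begin{lemma}\label{l:shrink}
Consider a sequence of types, each a child of the previous one. If their leading coefficients eventually have constant sign, then $q_j-p_j\to0$.
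\end{lemma}

\begin{proof}
By reflection, we can assume that every type is a child of the polynomial $P_1$ of its parent. If the lengths do not tend to zero, then \eqref{e:children} gives
\[
\sum_{\text{left steps}}\frac{z_j}{2+z_j}+\sum_{\text{right steps}}\frac1{1+2z_j}<\infty .
\]
So $z_j\to0$ along left steps and $z_j\to\infty$ along right steps. A left step produces $z_{j+1}\leq4$, so for large $j$ it cannot be followed by a right step. Thus the steps are eventually all left or all right. In the first case $z_{j+1}\geq z_j>0$ as soon as $z_j\leq1$, which contradicts $z_j\to0$. In the second case $z_j\leq C+2j$, and the series diverges.
\end{proof}

\subsection{Splitting shocks}

A \emph{patch} of a solution $u$ is a closed six dimensional cube $D$, orthogonal to $\xi_P$ for some type, in a neighborhood of which $u$ is the planar shock with value $q$ on the side to which $\xi_P$ points and $p$ on the other. Its \emph{profile} is
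\[
\pi_D(v)=\cH^6(D)\,|\xi_P|^{-1}P(v)\one_{p<v<q},
\]
and its \emph{mass} is $\int\pi_D=\nu(D)$.

\begin{lemma}\label{l:gadget}
Let $D$ be a patch, and let $O$ be a bounded open neighborhood of $D$ in which $u$ is the planar shock. Let $\theta>0$ and $0<s<1$. We can modify $u$ in a compact subset of $O$ so that the following hold.
\begin{enumerate}
\item[(i)] The new function is an entropy solution, with values in $[p-\theta,q+\theta]$ in $O$.
\item[(ii)] The source changes by a function $g'\in BV$, supported in $O$, with $\|g'\|_\infty+\|g'\|_{W^{s,1}}\leq\theta$.
\item[(iii)] There are finitely many disjoint patches $D'\subset O$, whose types are children of the type of $D$, such that $\|\sum_{D'}\pi_{D'}-\pi_D\|_{L^1}\leq\theta\int\pi_D$. The roots of their polynomials are within $\theta$ of the convex hull of the roots of $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each of the two steps, a parameter $r>0$ is chosen last, and constants do not depend on $r$. The new source will be $O(r)$ in $L^\infty$ and bounded in $BV$. This gives (ii), because $\|g'\|_{W^{s,1}}\leq C\|g'\|_{L^1}^{1-s}\|g'\|_{BV}^s$.

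\medskip
\emph{Step 1: corrugation.} Multiply $P_1$ and $P_2$ by positive constants so that $P_1'(q)=P_2'(q)=P'(q)<0$. Then $P=tP_1+(1-t)P_2$ with $0<t<1$. We use affine coordinates $(y,h)\in\R^6\times\R$ in which $\nabla h=\xi_P$, $D\subset\{h=0\}$, and $y$ is constant in the direction $a(q)$. The function $l=(\xi_{P_1}-\xi_{P_2})\cdot x$ depends on $y$ only.

We choose the following smooth functions.
\begin{itemize}
\item A $1$-periodic function $f$ with $1\leq f\leq3$ and $t-1\leq f'\leq t$. We require that $f'=t-1$ on an interval of length almost $t$, and $f'=t$ on an interval of length almost $1-t$.
\item A function $\phi(y)\geq0$, compactly supported in the interior of $D$, with $\phi>4$ on most of $D$.
\item A function $F(\alpha_1,\alpha_2)$, equal to $\min(\alpha_1,\alpha_2)$ when $|\alpha_1-\alpha_2|\geq1$, whose partial derivatives satisfy $F_1,F_2\geq0$ and $F_1+F_2=1$.
\item A cutoff $\chi(h)$, equal to one near zero, with support so small that $D\times\supp\chi\subset O$.
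\end{itemize}
Let $\psi(y)=rF(f(l/r),\phi(y))$, which vanishes where $\phi=0$. The normal $\nabla(h-\psi)$ to the graph of $\psi$ corresponds to the polynomial
\[
P_y=F_1\big[(t-f')P_1+(1-t+f')P_2\big]+F_2\big[P-r\,\nabla_x\phi\cdot(A(v)-A(p))\big],
\]
which vanishes at $p$. Fix a small $\delta>0$. For small $r$, both brackets are nonnegative on $[p,q-\delta]$, the second one because $p$ is a simple root of $P$. Both have derivative at most $-c<0$ on $[q-\delta,q+\delta]$. Also $P_y(q)=-rF_2\nabla_x\phi\cdot(A(q)-A(p))$.

By the implicit function theorem, $P_y$ has a root $q+w(y)$, with $|\nabla^iw|\leq Cr^{1-i}$ for $i=0,1,2$, and $P_y\geq0$ on $[p,q+w(y)]$. The function $w$ vanishes where $\phi=0$ and where $\phi>4$. We redefine
\[
u=p\quad\text{for }h<\psi(y),\qquad u=q+w(y)\chi(h)\quad\text{for }h>\psi(y).
\]
Condition \eqref{e:oleinik} holds on the graph. Above it, the source is
\[
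a(u)\cdot\nabla u=P'(q)\,w\,\chi'+(a(u)-a(q))\cdot\nabla u .
\]
This is $O(r)$ and has a bounded gradient. The area of the graph is bounded, so the source is bounded in $BV$.

Where $\phi>4$ and $f'$ equals $t-1$ or $t$, the new solution is a planar shock between $p$ and $q$, with polynomial $P_1$ or $P_2$ respectively. The dissipation on the graph is a fixed constant times $P_y(v)\dd y$. For small $r$, the two kinds of faces cover fractions of $D$ close to $t$ and $1-t$. So we can select finitely many disjoint closed cubes in the interior of these faces, whose profiles add up to a function as close to $\pi_D$ as we wish.

\medskip
\emph{Step 2: opening.} We work in disjoint neighborhoods of these cubes. Fix one of them, and now write $P$ for its polynomial and $c\in(p,q)$ for the double root, so that $P''(c)>0$. Take coordinates $(y,h)$ and a cutoff $\chi$ as before. Let $0\leq\phi(y)\leq1$ be smooth, compactly supported in the interior of the cube, and equal to one on most of it.

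The normals to the two graphs $h=\pm r\phi^3$ correspond to polynomials $P_y^\pm$ with $(P^\pm_y)'=P'+O(r\phi^2)$. Put $c^\pm=c\pm Lr\phi^2$. For a small fixed $\delta$, a large fixed $L$ and small $r$, the polynomial $P_y^+$ is nondecreasing on $[c^+,c+\delta]$, and $P_y^-$ is nonincreasing on $[c-\delta,c^-]$.

Moreover, $P_y^\pm-P_y^\pm(c^\pm)=P+O(r)$, and $p$, $q$ are simple roots of $P$. Hence there are smooth functions $w^\pm(y)$, which are $O(r)$ in $C^2$ and vanish where $\phi=0$, such that \eqref{e:oleinik} holds for $P_y^+$ on $[c^+,q+w^+]$ and for $P_y^-$ on $[p+w^-,c^-]$. Let $\sigma:\R\to[-1,1]$ be smooth, with $\sigma(t)=\pm1$ for $\pm t\geq1/2$. We redefine
\[
u=\begin{cases}
q+w^+(y)\chi(h)&\text{for }h>r\phi^3,\\
u^\circ:=c+Lr\phi^2\,\sigma\big(h/(r\phi^3)\big)&\text{for }|h|<r\phi^3,\\
p+w^-(y)\chi(h)&\text{for }h<-r\phi^3 .
\end{cases}
\]
All jumps satisfy \eqref{e:oleinik}; where $\phi=0$, the jump is the original one. In the two outer regions, the source is $O(r)$ in $C^1$.

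In the middle region, $\partial_hu^\circ=O(\phi^{-1})$ and $\nabla_yu^\circ=O(r\phi)$. The coefficient of $\partial_hu^\circ$ in $a(u^\circ)\cdot\nabla u^\circ$ is $P'(u^\circ)=O(r\phi^2)$. So the source there is $O(r\phi)$. Differentiating once more, its gradient is $O(\phi^{-2})$. The region has thickness $2r\phi^3$, so this gradient has integral $O(r)$.

The set $\{\phi=0\}$ causes no difficulty. If we define $u^\circ$ by the same formula for all $h$, and as $c$ where $\phi=0$, then both $u^\circ$ and $a(u^\circ)\cdot\nabla u^\circ$ are continuous and belong to $W^{1,1}_{loc}$. Thus the new source is $O(r)$ in $L^\infty$ and in $BV$.

In the interior of $\{\phi=1\}$ we have two parallel planar shocks, with polynomials $P-P(c^-)$ and $P-P(c^+)$. For small $r$ they are a left and a right child, and their profiles add up to nearly the original one. Selecting disjoint cubes in them gives (iii). The last statement of (iii) holds if $b$ and $r$ are small.
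\end{proof}

\subsection{The iteration}

\begin{proof}[Proof of Theorem \ref{t:example}]
Let $u_0$ be a planar shock of any type, and let $D_0$ be a patch of $u_0$, with mass $m_0$. Fix a decreasing sequence $\theta_j>0$ whose sum is small, and in particular less than $1/2$.

Suppose we have $u_j$ and its patches of generation $j$. For each such patch $D$, choose an open neighborhood $O_D$ in which $u_j$ is a planar shock. We require that the closures $\overline{O_D}$ be disjoint, that each be contained in the neighborhood chosen for its parent, and that their total volume be at most $2^{-j}$. We apply Lemma \ref{l:gadget} in each $O_D$, with $s=1-1/(j+2)$ and with $\theta$ equal to $\theta_j$ divided by the number of patches. This defines $u_{j+1}$ and the patches of generation $j+1$.

The functions $u_j$ converge boundedly and in $L^1_{loc}$ to a function $u$. The sources converge in $L^\infty$, and in $W^{s,1}$ for every $s<1$, to a function $g$ with $\|g\|_\infty\leq\sum\theta_j$. So $u$ is an entropy solution with source $g$. The dissipation measures $\nu_j$ converge weakly to $\nu$, because $\nu=ug-\dv q_\eta(u)$ for $\eta(v)=v^2/2$. If $D$ has generation $j$ and interval $[p,q]$, then
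\begin{equation}\label{e:range}
p-\theta_j\leq u\leq q+\theta_j\qquad\text{in }O_D .
\end{equation}

Choose a random branch $D_0,D_1,\dots$, selecting $D_{j+1}$ among the children of $D_j$ with probability proportional to its mass. Let $\pi_j=\pi_{D_j}/\int\pi_{D_j}$. By Lemma \ref{l:gadget}(iii),
\[
\big\|\E[\pi_{j+1}\,|\,D_0,\dots,D_j]-\pi_j\big\|_{L^1}\leq2\theta_j .
\]
Each moment of $\pi_j$ is therefore a bounded martingale up to summable errors, and it converges almost surely.

Suppose that the moments converge and that the nested intervals $[p_j,q_j]$ converge to an interval of positive length. The moments of order at most seven determine the polynomial that defines $\pi_j$, so these polynomials converge to a nonzero limit. Their roots are bounded, so the limit has degree seven. Then the leading coefficients eventually have constant sign, and Lemma \ref{l:shrink} gives a contradiction. We conclude that $q_j-p_j\to0$ almost surely.

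Let $\mathcal B$ be a compact set of branches, with probability at least $1/2$, along which $q_j-p_j\to0$. Let $K_j$ be the union of the sets $\overline{O_D}$ over the patches of generation $j$ that lie on a branch in $\mathcal B$, and put $K=\bigcap_jK_j$. This is a compact set of measure zero. Each of its points determines a branch in $\mathcal B$, so $u$ is continuous at that point by \eqref{e:range}.

A patch of generation $i$ has mass at least $m_0\prod_l(1-\theta_l)\geq m_0/2$ times the probability that the branch passes through it. Hence $\nu_i(K_j)\geq m_0/4$ for all $i\geq j$. Since $K_j$ is compact, $\nu(K_j)\geq m_0/4$. Letting $j\to\infty$, we obtain $\nu(K)\geq m_0/4$.
\end{proof}

\end{document}
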